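# NOETHER–LEFSCHETZ POINTS ON CURVES: RAMIFICATION AND FINITENESS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. *We consider a smooth projective family with full monodromy over a curve defined over $\overline{\mathbf Q}$, and the points whose fibres carry an unexpected algebraic cycle. We prove that their ramification indices at all large primes are bounded by a single constant. We deduce that there are only finitely many such points, as the Zilber–Pink conjecture predicts, whenever the family is independent of sufficiently many of its Galois conjugates.*

## Introduction and brief summary

A Lefschetz pencil of surfaces of degree $d\ge5$ in $\mathbf P^3$ is expected to have only finitely many smooth members of Picard number $>1$. This statement, attributed to de Jong, is a basic case of the Zilber–Pink conjecture for variations of Hodge structure ([Kl17], [BKU24]).

The geometric part of that conjecture is proved in [BKU24], but it does not cover isolated points. Differential and geometric methods apply to points and varieties not defined over $\overline{\mathbf Q}$ ([PS21], [KT25]). Over $\overline{\mathbf Q}$ there has been much progress for Shimura varieties: see [DO23], [OA26], [Pa26], and the recent announcement [OA26b], which we have not seen. The first three of these papers concern families of abelian varieties, for which isogeny estimates are available. For general families, height bounds are known under degeneration hypotheses ([Ur23]), and Picard jumping loci are $p$-adically nowhere dense ([MP12]).

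We use no heights. Our first result, Theorem 1.3, bounds the ramification of the points in question on every curve. It is an analogue of Coleman's theorem on torsion points [Co87]. The second, Theorem 1.4, gives finiteness under a hypothesis on Galois conjugates. For pencils that are nowhere tangent to a $PGL_4$-orbit, it settles the problem unless the cross-ratios of the singular members generate a field of bounded Galois exponent (Corollary 5.2). This falls short of the full conjecture: in particular, Theorem 1.4 says nothing about families defined over $\mathbf Q$.

Sec. 1 contains the statements, and sec. 2 recalls the $p$-adic period map. In sec. 3 we bound ramification with a Wronskian attached to an ideal of codimension two, a device that Corvaja and Zannier [CZ08] used for greatest common divisors in function fields. In sec. 4 we study a point together with its Frobenius conjugates. This is the viewpoint of Buium's $p$-jets [Bu96], in a rigid analytic form close to that of Dogra and Saha [DS26]. The $p$-adic use of the Ax–Schanuel theorem follows Lawrence and Venkatesh [LV20]. Sec. 5 treats pencils.

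## 1. Special points: setting and statements

**1.1. Families.** Fix $\overline{\mathbf Q}\subset\mathbf C$. A *family* is a polarised smooth projective morphism $f:X\to C$ with connected fibres of dimension $w$, where $C$ is a smooth connected curve over $\overline{\mathbf Q}$. Let $V$ be the primitive part of $R^wf_*\mathbf Q$, and let $b$ be its rank. Let $G$ be the symplectic or special orthogonal group of the cup product on $V$. We always assume that *the Lie algebra of $G$ is absolutely simple, and that the connected algebraic monodromy group is $G$.*

Denote by $\mathbb F$ the variety of self-dual filtrations with the Hodge numbers of $V$. If $w$ is even, the middle Hodge number is nonzero: otherwise $F^{w/2}=F^{w/2+1}$ would be flat by Griffiths transversality. Hence $G$ acts transitively on $\mathbb F$.

Any construction which is defined over $\mathbf Q$ and invariant under similitudes of $V$ makes sense in each cohomological realisation. We keep the same notation in all of them.

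**1.2. Types.** Fix integers $r,j$ with $rw=2j$. For a nonzero tensor $c\in V^{\otimes r}$ put
$$Y_c=\{F\in\mathbb F:\ c\in F^j(V^{\otimes r})\}.$$
A *type* is a constructible subset $\mathcal T\subset\mathbf P(V^{\otimes r})$, defined over $\mathbf Q$ and stable under similitudes. Put
$$\delta=\dim\mathcal T,\qquad \kappa=\min_{[c]\in\mathcal T}\operatorname{codim}_{\mathbb F}Y_c .$$
A point $x\in C(\overline{\mathbf Q})$ is *special* if some algebraic cycle class on $X_x^r$ has a component in $V_x^{\otimes r}$ that spans a line of $\mathcal T$. From now on *we assume $\kappa\ge2$*, which is the range where finiteness is expected.

**1.2.1. Examples.** a) Let $w=2j$, $r=1$ and $\mathcal T=\mathbf P(V)$. The special points are those whose fibre has a nonzero primitive algebraic class. Here $\delta=b-1$ and $\kappa=\dim F^{j+1}$. Indeed, $G$ has two orbits on $\mathbf P(V)$. The form is not identically zero on $F^j$, so each orbit meets $\mathbf P(F^j)$ in codimension $\dim F^{j+1}$. By homogeneity this is also the codimension of $Y_c$. For surfaces, $\kappa=p_g$.

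b) Let $w=3$, with Hodge numbers $(1,1,1,1)$. Take $r=2$, and let $\mathcal T$ consist of the self-adjoint involutions with two-dimensional eigenspaces. The special points are those where an algebraic correspondence splits $V_x$ into two orthogonal planes. Here $\dim\mathbb F=4$ and $Y_c$ is a union of copies of $\mathbf P^1\times\mathbf P^1$, so $\kappa=2$. Also $\delta=10-6=4$.

**1.3. Theorem.** *Let the family be defined over a number field $K$. There are constants $E$ and $p_0$ with the following property. For every special point $x$ and every prime $p\ge p_0$, all ramification indices of $K(x)$ above $p$ are at most $E$.*

Consider two families over $C$ and $C'$ with the same Hodge numbers. We call them *linked* if there is an irreducible complex curve in $C\times C'$, dominating both factors, on whose normalisation the connected algebraic monodromy group of $V\oplus V'$ is smaller than $G\times G'$. This generalises the relation of being isogenous along a correspondence.

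**1.4. Theorem.** *Let $n\ge2$ satisfy $n(\kappa-1)\ge\delta$. Suppose that for some $\sigma\in\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q)$, no two of the families $X^{\sigma^i}\to C^{\sigma^i}$, $0\le i<n$, are linked. Then $C$ has only finitely many special points.*

## 2. Periods on residue discs

**2.1. Models.** In proving either theorem we may shrink $C$, pass to a finite cover, and enlarge $K$. By semistable reduction in characteristic zero, we may therefore assume that $f$ extends to a projective semistable morphism over the smooth completion $\overline C$. We may also assume that $K/\mathbf Q$ is Galois. Put $D=\overline C\setminus C$.

Let $H$ be the primitive part of the relative logarithmic de Rham cohomology in degree $w$. It is a vector bundle on $\overline C$. It carries a logarithmic connection with nilpotent residues, a perfect horizontal pairing, and a filtration by subbundles which gives a section of $\mathbb F(H)$. All these data spread out over $\mathcal O_K$ with finitely many primes inverted. The prime $p$ will always be large enough for this, and unramified in $K$.

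Put $W=W(\overline{\mathbf F}_p)$ and $K_0=W[1/p]$, and let $v$ be the valuation of $\overline K_0$ with $v(p)=1$. Fix an embedding $\overline{\mathbf Q}\subset\overline K_0$. In sec. 2 and 3, $\sigma$ denotes an automorphism of $\overline K_0$ extending the Frobenius of $K_0$.

**2.2. Frobenius.** Logarithmic crystalline cohomology makes $H$ a logarithmic $F$-crystal ([HK94]). Let $\Delta$ be a residue disc of $\overline C$ over $W$. Choose a coordinate $t$ on it, vanishing on $D$ if $\Delta$ meets $D$. Relative to $\sigma$ and $t\mapsto t^p$, Frobenius is a horizontal semilinear endomorphism $\Phi$ of $H\otimes W[[t]]$. It multiplies the pairing by $p^w$. Thus both its matrix and $p^w$ times the inverse matrix have entries in $W[[t]]$.

Let $\mathcal O_\Delta\subset K_0[[t]]$ be the ring of series converging on the open unit disc. Let $H_0$ be the fibre of $H$ at $t=0$, over $K_0$. Dwork's trick ([Ke10], Proposition 17.5.1) gives a trivialisation
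$$H\otimes\mathcal O_\Delta\cong H_0\otimes\mathcal O_\Delta,\qquad \nabla=d+N\,\frac{dt}{t},\tag{2.1}$$
which is the identity at $t=0$. Here $N$ is nilpotent, and $N=0$ if $\Delta$ does not meet $D$.

Since $N$ is nilpotent, horizontal tensors are constant in (2.1). In particular the pairing is constant, and $\Phi$ is induced by a $\sigma$-semilinear similitude $\varphi$ of $H_0$ with $N\varphi=p\varphi N$. The Hodge filtration becomes an analytic map
$$\pi:\Delta\to\mathbb F(H_0).$$

**2.3. Proposition.** *Let $x\in\Delta$ be special. Then there is a tensor $c\in H_0^{\otimes r}$ with $[c]\in\mathcal T$ such that*
$$\varphi c=p^jc,\qquad Nc=0,\qquad \pi(x)\in Y_c .$$

**Proof.** Let $L/K_0$ be a finite extension over which $x$ and the cycle are defined. If $\Delta$ does not meet $D$, take the relevant component of the crystalline cycle class. Under the Berthelot–Ogus isomorphism [BO83], which is (2.1) evaluated at $x$, it becomes the de Rham class.

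Suppose that $\Delta$ meets $D$. The fibre over $\mathcal O_L$ has local equations $y_1\cdots y_l=t(x)$. The semistable comparison theorem ([Ts99]; for these models, [CK19], Theorem 9.5) identifies $D_{st}(V_x\otimes\mathbf Q_p)$ with the primitive Hyodo–Kato cohomology of this fibre, compatibly with the pairings.

We compute the latter by base change. Let $\varpi$ be a uniformiser of $L$, and write
$$t(x)=[\alpha]\,u(\varpi)\,\varpi^l,$$
where $[\alpha]$ is a Teichmüller representative and $u\in1+zW[z]$. Pull back $H$ along $t=[\alpha]u(z)z^l$. The fibre at $z=0$ is $(H_0,\varphi,lN)$. The Frobenius equivariant trivialisation of the pull-back differs from (2.1) by $\exp(N\log u(z))$. So the Hodge filtration on $D_{st}\otimes L$ is $\exp(N\log u(\varpi))\,\pi(x)$.

The cycle gives a Galois invariant element of $V_x^{\otimes r}\otimes\mathbf Q_p(j)$. It corresponds to a tensor $c$ with $\varphi c=p^jc$ and $Nc=0$, lying in the $j$-th step of that filtration. Since $Nc=0$, we get $\pi(x)\in Y_c$. The comparison isomorphism is a similitude, so $[c]\in\mathcal T$. ∎

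## 3. A Wronskian bound for ramification

**3.1. Choice of a degree.** For $F\in\mathbb F$ consider the line
$$\lambda_F=\bigotimes_{i=1}^w\det F^i\subset V^{\otimes s},\qquad s=\sum_{i=1}^w\dim F^i .$$
This defines a projective embedding of $\mathbb F$. For $a\ge1$ let $R\subset V^{\otimes sa}$ be the span of all the lines $\lambda_F^{\otimes a}$. It is generated by a highest weight vector, so it is an irreducible $G$-module. For a closed subset $Y\subset\mathbb F$, let $R(Y)\subset R$ be the span of the lines with $F\in Y$.

Put $q=\dim\mathbb F$. As functions of $a$, the dimensions of $R$ and $R(Y)$ are the Hilbert functions of $\mathbb F$ and $Y$. So $m:=\dim R$ grows like $a^q$. The sets $Y_c$ with $[c]\in\mathcal T$ form a bounded family and have dimension at most $q-2$. Hence
$$k_0:=\max_{[c]\in\mathcal T}\dim R(Y_c)=O(a^{q-2}).$$
We may therefore fix $a$, independently of $p$, so that
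$$m-k_0\ \ge\ 2wsak_0+2.\tag{3.1}$$

**3.2. The Wronskian form.** Let $\mathcal R\subset H^{\otimes sa}$ be the flat subbundle corresponding to $R$. Locally on $\overline C$, choose:

- a generator $\xi$ of the line subbundle $\lambda^{\otimes a}\subset\mathcal R$ given by the Hodge filtration;
- a generator $\theta$ of the logarithmic tangent sheaf;
- a trivialisation of $\det\mathcal R$.

For $1\le k\le k_0$ define a linear form on $\Lambda^k\mathcal R$ by
$$\ell(y)=y\wedge\xi\wedge\nabla_\theta\xi\wedge\dots\wedge\nabla_\theta^{m-k-1}\xi ,\tag{3.2}$$
and put $\ell_i=\nabla_\theta^i\ell$. If $y$ is horizontal, then $\ell_i(y)=\theta^i(\ell(y))$.

Other choices multiply $\ell$ by a unit. So for every $A$, the forms $\ell_0,\dots,\ell_A$ define an ideal sheaf $I_A$ on the Grassmann bundle $\operatorname{Gr}(k,\mathcal R)$ over $\overline C$.

**3.2.1. Lemma.** *There is an $A\ge1$ such that, for all $k\le k_0$, the ideal $I_A$ contains the $A$-th power of the ideal of $D$.*

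**Proof.** Work over $\mathbf C$, in a flat frame near a point of $C$. The values of $\xi$ span a subspace of $R$ which is unchanged by analytic continuation. It is therefore monodromy invariant, and equals $R$.

Let $U\subset R$ be any subspace of dimension $k$, and let $y$ generate $\Lambda^kU$. The $m-k$ coordinates of $\xi$ in $R/U$ are linearly independent functions. Up to a unit, their Wronskian is $\ell(y)$, which is thus not identically zero. So some $\ell_i(y)$ is nonzero at the given point.

By noetherianity, $I_A$ has no zeros above $C$ for large $A$. The Nullstellensatz then gives the assertion, after increasing $A$. ∎

Choose $p_0$ so that the following hold on the integral model for all $p\ge p_0$: the inclusions of the lemma are valid, and $\Lambda^k\mathcal R$ is a subbundle of $H^{\otimes sak}$ for all $k\le k_0$.

**3.3. Gauss valuations.** For $\nu>0$ and $g=\sum g_it^i\in\mathcal O_\Delta$ put
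$$v_\nu(g)=\min_i\,\bigl(v(g_i)+i\nu\bigr).$$
This is a valuation, and $v_\nu(g)$ is nondecreasing in $\nu$. For a section of a bundle on the model, take the minimum over its coordinates in a $W[[t]]$-basis. On $\Delta$ we use $\theta=t\,d/dt$ or $\theta=d/dt$, according to whether or not $\Delta$ meets $D$. We take the other choices in 3.2 to be integral.

**3.3.1. Lemma.** *Let $y\ne0$ be a horizontal decomposable section of $\Lambda^k\mathcal R\otimes\mathcal O_\Delta$, with $1\le k\le k_0$. Then*
$$v_\nu(y)\ \le\ v_\nu(\ell(y))\ \le\ v_\nu(y)+2A\nu.\tag{3.3}$$

**Proof.** The first inequality holds because $\ell$ is integral. After rescaling, $y$ defines a point of the Grassmann bundle over the valuation ring of $v_\nu$. By Lemma 3.2.1, for some $i\le A$ we have
$$v_\nu(\ell_i(y))\le v_\nu(y)+A\nu .$$
Now $\ell_i(y)=\theta^i\ell(y)$, and $\theta$ lowers $v_\nu$ by at most $\nu$. This gives the second inequality. ∎

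**3.4. Proposition.** *For $p\ge p_0$, every special point has degree at most $E:=2A$ over $K_0$.*

**Proof.** Let $x\in\Delta$ be special. Let $P\in W[t]$ be the minimal polynomial of $t(x)$ over $K_0$, and let $e$ be its degree. Choose $c$ as in Proposition 2.3.

The space $R(Y_c)$ is stable under $\operatorname{Gal}(\overline K_0/K_0)$, so it descends to a subspace $U\subset H_0^{\otimes sa}$. Its dimension $k$ satisfies $1\le k\le k_0$. Both $\varphi\otimes\sigma$ and the operators $\exp(zN)$ preserve $Y_c$. Hence $U$ is stable under $\varphi$ and $N$.

Let $y$ generate $\Lambda^kU$. Then $Ny=0$, so by (2.1) we may regard $y$ as a horizontal decomposable section. We compare the size of $\ell(y)$ on two circles.

*Upper estimate.* We have $\varphi y=\beta y$ for some $\beta\in K_0^\times$. Since $y$ is a tensor of degree $sak$, the integrality statement in 2.2 gives $v(\beta)\le wsak$. In a $W[[t]]$-basis,
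$$\beta\,y(t)=\Phi(t)^{\otimes sak}\,y^\sigma(t^p).$$
The matrix on the right is integral, so $v_{p\nu}(y)\le v(\beta)+v_\nu(y)$ for all $\nu>0$. Together with (3.3), this gives
$$v_\nu(\ell(y))-v_{\nu/p}(\ell(y))\ \le\ wsak+2A\nu.\tag{3.4}$$

*Lower estimate.* Since $\pi(x)\in Y_c$, the image of $\xi$ in $(R/U)\otimes\mathcal O_\Delta$ vanishes at $t(x)$. Its coefficients lie in $K_0$, so it is divisible by $P$. The connection preserves $U\otimes\mathcal O_\Delta$. The Leibniz rule applied to (3.2) now shows that
$$\ell(y)=P^{m-k}g\quad\text{with }g\in\mathcal O_\Delta .$$
We have $P\equiv t^e \bmod p$. Hence $v_\nu(P)=e\nu$ for $\nu\le1/e$. Take $\nu=1/e$. As $v_\nu(g)\ge v_{\nu/p}(g)$, we obtain
$$v_\nu(\ell(y))-v_{\nu/p}(\ell(y))\ \ge\ (m-k)\Bigl(1-\frac1p\Bigr)\ \ge\ \frac{m-k}{2}.\tag{3.5}$$

By (3.1), the right side of (3.5) is at least $wsak+1$. Comparison with (3.4) gives $1\le 2A/e$. ∎

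The embedding $\overline{\mathbf Q}\subset\overline K_0$ was arbitrary, so Theorem 1.3 follows. We also record that every special $x\in\Delta$ satisfies
$$v(t(x))\ge1/E.\tag{3.6}$$

**3.5. Remark.** The assumption $\kappa\ge2$ was used only to obtain (3.1), and it cannot be dropped. For complex multiplication in a family of elliptic curves one has $\kappa=1$, and the points of conductor $p^i$ have unbounded ramification at $p$.

## 4. Frobenius conjugates and finiteness

**4.1. Ax–Schanuel.** We use Theorem 1.1 of [BT19] in the following form. Let $S$ be a smooth complex variety carrying a polarised integral variation of Hodge structure. Let $\check D$ be the compact dual attached to its connected algebraic monodromy group, and let $Z\subset\check D$ be an algebraic subvariety. Let $\mathcal U$ be an irreducible analytic component of the inverse image of $Z$ under a local period map. If
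$$\dim S-\dim\mathcal U<\operatorname{codim}Z,$$
then $\mathcal U$ lies in a proper weak Mumford–Tate subvariety. In particular, the Zariski closure of $\mathcal U$ has a strictly smaller connected monodromy group than $S$.

**4.2. Proposition.** *Let $X_i\to C_i$, $0\le i<n$, be families with the same Hodge numbers. Choose points $Q_i\in C_i(\overline K_0)$, and identify the de Rham fibres at these points by similitudes. Let $\hat\pi_i$ be the formal period map at $Q_i$, and let $\gamma_i$ be a nonconstant formal arc at $Q_i$. Suppose that the arc $(\hat\pi_i\circ\gamma_i)_i$ lies in a closed subvariety $Z\subset\mathbb F^n$ of codimension at least $n$. Then two of the families are linked.*

**Proof.** The hypotheses are algebraic, so we may transport them along an isomorphism $\overline K_0\cong\mathbf C$ over $\overline{\mathbf Q}$. The formal period maps then converge.

Put $S=\prod C_i$. The germs of holomorphic functions at $(Q_i)$ which vanish on $(\gamma_i)$ form a prime ideal. This ideal defines an irreducible analytic germ in the inverse image of $Z$, on which no projection to $C_i$ is constant. Let $\mathcal U$ be a component of the inverse image containing this germ, and let $\Sigma$ be its Zariski closure.

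We have $\dim S-\dim\mathcal U\le n-1$. By 4.1, the connected monodromy group of $\Sigma$ is a proper subgroup of $G^n$. It surjects onto each factor, because $\Sigma$ dominates each $C_i$. The Lie algebra of $G$ is simple, so by Goursat's lemma the projection to some pair of factors $i\ne i'$ is not surjective. The image of $\Sigma$ in $C_i\times C_{i'}$ is therefore not dense. Its closure is a curve which links the two families. ∎

**4.3. Tuples of conjugates.** We now prove Theorem 1.4. By Chebotarev's theorem, we can choose $p\ge p_0$ and an embedding $\overline{\mathbf Q}\subset\overline K_0$ such that Frobenius agrees on $K$ with the given automorphism. So the two meanings of $\sigma$ give the same conjugate curves $C_i=C^{\sigma^i}$, with bundles $H^{(i)}$. To a special point $x$ we attach
$$\underline x=(x,\sigma x,\dots,\sigma^{n-1}x)\in\prod C_i(\overline K_0).$$

Let $\Delta_i$ be the conjugate of a residue disc $\Delta$, with coordinate $t_i$. The linearisation of $\varphi^i$ is a similitude
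$$\beta_i:\ H_0\otimes_{K_0,\sigma^i}K_0\to H_0 .$$
It carries the residue of $H^{(i)}$ to a multiple of $N$. Composing the period map of $\Delta_i$ with $\beta_i$ gives $\pi_i:\Delta_i\to\mathbb F(H_0)$. For $x$ and $c$ as in Proposition 2.3,
$$\pi_i(\sigma^ix)=(\varphi\otimes\sigma)^i\,\pi(x)\in Y_c .\tag{4.1}$$

Let $Z_N\subset\mathbb F(H_0)^n$ be the Zariski closure of the union of the sets $Y_c^n$, taken over all $[c]\in\mathcal T$ with $Nc=0$. Then
$$\operatorname{codim}Z_N\ \ge\ n\kappa-\delta\ \ge\ n.\tag{4.2}$$
The variety $Z_N$ is stable under $\exp(zN)$ acting on any single factor. By (4.1), the map $(\pi_i)_i$ sends $\underline x$ into $Z_N$.

**4.4. Lemma.** *There are finitely many affinoids in $\prod\overline C_i$, with closed analytic subsets $\mathcal Z$, such that:*

*a) every tuple $\underline x$ lies in one of the sets $\mathcal Z$;*

*b) each $\mathcal Z$ is covered by polydiscs $\prod\Delta_i$ as in 4.3, and in each of them $(\pi_i)_i$ maps $\mathcal Z$ into $Z_N$.*

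**Proof.** Only finitely many discs meet $D$. For each of them take the closed polydisc $v(t_i)\ge1/E$, and in it the inverse image of $Z_N$. By (3.6) this contains $\underline x$ for all special $x\in\Delta$.

Cover the complement of $D$ in the formal model by finitely many affine opens $\mathcal V$, each with an étale coordinate $u$. We write $u$ also for its conjugates. Let $T$ be the space of tuples $(z_i)$ such that $z_0$ lies in the generic fibre of $\mathcal V$, the reduction of $z_i$ is the image of the reduction of $z_0$ under the $i$-th relative Frobenius, and
$$v\bigl(u(z_i)-u(z_0)^{p^i}\bigr)\ge1/E .$$
Since $u$ is étale, $T$ is the product of the generic fibre of $\mathcal V$ with a closed polydisc. So it is an affinoid.

If a special $x$ reduces into $\mathcal V$, then $\underline x\in T$. Indeed, by (3.6), $u(x)$ is congruent to a Teichmüller representative $[\alpha]$ modulo $p^{1/E}$. Hence both $u(\sigma^ix)$ and $u(x)^{p^i}$ are congruent to $[\alpha]^{p^i}$.

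The space $T$ lies in the tube of the graph of the Frobenius iterates. Since $H$ is a convergent $F$-isocrystal on $\mathcal V$, there are horizontal similitudes $\mathrm{pr}_i^*H^{(i)}\cong\mathrm{pr}_0^*H$ on all of $T$. On each residue polydisc they restrict to the $\beta_i$. We thus get $n$ analytic filtrations on $\mathrm{pr}_0^*H$.

Let $\mathcal Z\subset T$ be the locus where this $n$-tuple lies in $Z_0$. This is a well defined closed analytic condition, because $Z_0$ is defined over $\mathbf Q$ and invariant under similitudes. ∎

**4.5. End of the proof of Theorem 1.4.** Suppose that there are infinitely many special points. An affinoid has finitely many irreducible components. So some component $\mathcal Z'$ of some $\mathcal Z$ contains infinitely many tuples $\underline x$. The maps $x\mapsto\sigma^ix$ are injective, so no projection is constant on $\mathcal Z'$.

Choose a smooth point $Q=(Q_i)$ of $\mathcal Z'$ such that $Q_i\in C_i$ for all $i$, and such that every projection has nonzero differential at $Q$. There is a formal arc $(\gamma_i)$ in $\mathcal Z'$ through $Q$ with all $\gamma_i$ nonconstant.

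By (2.1), the formal period map at $Q_i$ can be written
$$\hat\pi_i=\exp\Bigl(N_i\log\frac{t_i}{t_i(Q_i)}\Bigr)\,\pi_i ,$$
where $N_i$ is a multiple of $N$. The exponential is omitted if $\Delta$ does not meet $D$. By the stability of $Z_N$ noted in 4.3, the arc $(\hat\pi_i\circ\gamma_i)_i$ lies in $Z_N$.

Now (4.2) and Proposition 4.2 show that two of the conjugate families are linked. This contradicts the hypothesis. ∎

## 5. Pencils of surfaces

**5.1. The seventeen conjugates.** Consider a Lefschetz pencil of surfaces of degree $d\ge5$ in $\mathbf P^3$, defined over $\overline{\mathbf Q}$. Its monodromy is Zariski dense in the orthogonal group ([De80], 4.4). In particular, members with transcendental parameter have Picard number one.

In Example 1.2.1 a) we have
$$\delta=d^3-4d^2+6d-4,\qquad \kappa=\binom{d-1}{3},$$
and therefore
$$17(\kappa-1)-\delta=\tfrac16(d-5)(11d^2-23d+36)\ \ge\ 0 .$$
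So Theorem 1.4 applies with $n=17$ in every degree $d\ge5$.

Its hypothesis can be checked on the set $S\subset\mathbf P^1$ of the $4(d-1)^3$ singular members. Call the pencil *transversal* if it is not tangent to a $PGL_4$-orbit at any smooth member. A general pencil is transversal. Indeed, the surfaces form a space $\mathbf P^M$ with $M\ge55$. The tangent lines to orbits form a family of dimension at most $M+14$, which is less than $2M-2$.

For an integer $\mu\ge1$, let $\mathbf Q^{(\mu)}$ be the compositum of all Galois extensions of $\mathbf Q$ whose group has exponent dividing $\mu$.

**5.2. Corollary.** *For every $d\ge5$ there is an integer $\mu$ with the following property. Take a transversal Lefschetz pencil of surfaces of degree $d$ over $\overline{\mathbf Q}$. Suppose that the cross-ratio of some four singular members is not in $\mathbf Q^{(\mu)}$. Then only finitely many smooth members have Picard number greater than one.*

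**Proof.** Let $\widetilde C\to\mathbf P^1$ be the double cover branched along $S$. Its genus $\gamma$ depends only on $d$. The local monodromies of $V$ are reflections, so $V$ extends to a variation of Hodge structure on $\widetilde C$.

*The period map of $\widetilde C$ is an immersion.* Above smooth members, this follows from transversality and Griffiths' infinitesimal Torelli theorem. Near a point above $S$, let $z$ be a local coordinate on $\widetilde C$. All periods of holomorphic $2$-forms along the vanishing cycle are zero at $z=0$. The period of a form which does not vanish at the node has a simple zero there. So $F^2$ moves to first order.

*If two transversal pencils are linked, their double covers have a common finite étale cover.* Let $\Gamma\subset\widetilde C\times\widetilde C'$ be a component of the inverse image of the closure of a link. The monodromy Lie algebra on $\Gamma$ is the graph of an isomorphism. So on a finite cover of $\Gamma$, the two local systems of Lie algebras are isomorphic.

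By the theorem of the fixed part, the flat homomorphisms between them form a Hodge structure of rank one and weight zero. The isomorphism therefore respects the Hodge filtrations. The subalgebra $F^0$ determines the point of $\mathbb F$, so the two period maps agree on $\Gamma$ up to an isomorphism of flag varieties. Both are immersions. Hence each branch of $\Gamma$ is the graph of a local biholomorphism, and the normalisation of $\Gamma$ is étale over both curves.

*At most $B=B(\gamma)$ curves of genus $\gamma$ are commensurable with a given one.* If the uniformising group is not arithmetic, its commensurator is a lattice [Ma91]. All the groups in question are conjugate to subgroups of index at most $84(\gamma-1)$ in this lattice, and the number of such subgroups is bounded in terms of $\gamma$. On the other hand, there are only finitely many arithmetic curves of genus $\gamma$ [Bo81].

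Now suppose that infinitely many smooth members have Picard number $>1$, and let $\sigma\in\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q)$ be arbitrary. Conjugates of the pencil are again transversal Lefschetz pencils, and commensurability is compatible with Galois conjugation. By Theorem 1.4 and 5.1, $\widetilde C$ is commensurable with $\widetilde C^{\sigma^i}$ for some $1\le i\le16$. It is then commensurable with every $\widetilde C^{\sigma^{il}}$.

Consequently $\sigma^{(16B)!}$ fixes the isomorphism class of $\widetilde C$, and hence that of $(\mathbf P^1,S)$. So it permutes the cross-ratios of $S$, of which there are at most $|S|^4$. Put $\mu=(16B)!\,(|S|^4)!$. Then $\sigma^\mu$ fixes every cross-ratio. As $\sigma$ was arbitrary, all cross-ratios lie in $\mathbf Q^{(\mu)}$. ∎

**5.3. Remarks.** *a)* The pencils covered by Corollary 5.2 are Zariski dense. A suitable cross-ratio is a nonconstant algebraic function of the pencil, since two singular members come together when the pencil becomes tangent to the discriminant. It suffices to make this function a root of unity of prime order $l>\mu+1$.

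*b)* For a family defined over $\mathbf Q$, the diagonal links all its conjugates, and the argument of sec. 4 gives no finiteness. Theorem 1.3 still applies. The points that escape sec. 4 include those of small degree over $\mathbf Q_p$, and we do not know how to exclude them.
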